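\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,geometry,amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\epsilon\varepsilon
\let\div\undefined
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\upd}{\mathrm{d}}
\newcommand{\Lie}{\mathcal{L}}
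\newcommand{\gsph}{g_{\mathrm{sph}}}
\newcommand{\gfl}{g_{\mathrm{fl}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}

\title{On asymptotically flat Ricci-flat manifolds\\ without bounded Killing fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every odd dimension $n\geq 5$, we construct complete, simply connected, asymptotically flat Ricci-flat manifolds that admit no non-zero bounded Killing field.
Thus the translation along the circle at infinity need not extend to a symmetry of the interior.
The examples have holonomy $\SO(n)$ and realize every positive second Betti number.
In dimension five, their isometry group is two-dimensional, so they are not toric.
\end{abstract}

\section{Introduction}

Ricci-flat manifolds whose end resembles the product of a circle with Euclidean space go back to Euclidean quantum gravity \cite{Haw}, where they describe black holes in thermal equilibrium.
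The terminology varies from author to author, so we fix ours first.
For $L>0$ and $A\in\SO(n-1)$, consider the flat manifold
\begin{align*}
E_{L,A}\coloneqq(\R\times\R^{n-1})\big/\bigl((\tau,x)\sim(\tau+L,Ax)\bigr),\qquad g_E\coloneqq\upd\tau^2+|\upd x|^2.
\end{align*}
A complete connected Riemannian manifold $(M^n,g)$ is called \emph{asymptotically flat (AF) with twist $A$} if the complement of a compact subset can be identified with $\{|x|>R\}\subset E_{L,A}$, for some $L$ and $R$, such that
\begin{align*}
|\nabla^l(g-g_E)|=O(|x|^{3-n-l})\qquad\text{for all }l\geq0.
\end{align*}
The model carries the parallel unit vector field $\partial_\tau$, the Euclidean counterpart of time translation.
This article is about the question whether the Einstein equation forces $M$ to inherit this symmetry:
\begin{quote}
\emph{Does every Ricci-flat AF manifold carry a non-zero bounded Killing field?}
\end{quote}

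The Riemannian Schwarzschild, Kerr and Myers--Perry metrics do.
In dimension four, a positive answer would have followed from the Euclidean black hole uniqueness conjecture \cite{Gib,Lap}.
That conjecture was disproved by Chen and Teo \cite{CT}, and Li and Sun \cite{LS} later found infinitely many further topological types.
All of these metrics, however, are toric and possess a bounded Killing field.
Such a field is also a standing hypothesis in much of the general theory, for instance in the uniqueness theorems \cite{MS,KL,AADNS} and in Ozuch's recent instability theorems in dimension four and higher \cite{Ozu}.

For related ends, the symmetry is known to extend when the holonomy is special.
Minerbe \cite{Min} proved this for hyperk\"ahler ALF manifolds of cyclic type, and Foscolo, Haskins and Nordstr\"om \cite{FHN} for ALC $G_2$-manifolds of cyclic type.
For negative Einstein constant, on the other hand, Delay \cite{Del} has constructed Poincar\'e--Einstein metrics with boundary Killing fields that do not extend.
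To our knowledge, the question above has not been decided in any dimension $n\geq4$.
We show that the answer is no.

\begin{theorem}\label{thm:main}
Let $n\geq5$ be odd and $j\geq1$.
There is a simply connected Ricci-flat AF manifold $(M^n,g)$ with $b_2(M)=j$ and holonomy $\SO(n)$ on which every bounded Killing field vanishes.
Its twist can be chosen to have finite order, and it can be chosen to have infinite order.
\end{theorem}

If the twist has finite order, then a finite cover of the end is asymptotic to the product $S^1\times\R^{n-1}$, and $\partial_\tau$ generates a circle action on the model.
In contrast to the results of \cite{Min,FHN}, we obtain:

\begin{corollary}\label{cor:circle}
The manifolds of Theorem~\ref{thm:main} admit no non-trivial isometric circle action with orbits of uniformly bounded length.
In particular, for a twist of finite order, the circle action at infinity does not extend isometrically to $M$.
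\end{corollary}

In dimension five, every model $E_{L,A}$ has an isometric action of a $3$-torus, and so do the Myers--Perry metrics.
This is not the case for our examples.

\begin{corollary}\label{cor:five}
For $n=5$, the manifolds in Theorem~\ref{thm:main} can be chosen to have an isometry group of dimension exactly two.
In particular, they are not toric.
\end{corollary}

The construction starts from a slowly rotating Myers--Perry metric on $\R^2\times S^{n-2}$.
Its bounded Killing field does not vanish on the bolt $\{0\}\times S^{n-2}$, but rotates it.
In odd dimensions, this metric has a free isometric circle action whose orbits on the bolt are, in general, not preserved by that rotation.
Dividing by a large cyclic subgroup makes the orbits short and leaves the end AF.
We then replace neighborhoods of $j$ short orbits by small Schwarzschild metrics.
The result can be corrected to a Ricci-flat metric if the orbits are placed near suitable closed geodesics.
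A bounded Killing field would have to move the small black holes, which is impossible.

Several ingredients have precedents.
Filling a collapsed region with a Riemannian black hole is the idea of Anderson's Dehn filling \cite{And}; see \cite{Kerr} for a recent collapsing construction with a Kerr bubble.
That a small black hole has to follow a geodesic is familiar from Lorentzian gluing \cite{Hin}.
The helical black rings of \cite{EHNO} break ambient symmetries through the position of a thin horizon.
Our Proposition~\ref{prop:kernel} is a Riemannian version of the absence of static perturbations shown by Ishibashi and Kodama \cite{IK}, and we prove it in the form that we need.

\begin{remark}
The examples do have unbounded Killing fields, and their twist is non-trivial.
The question remains open for trivial twist and in even dimensions, including dimension four.
Our method does not reach even dimensions because it needs free actions of large cyclic groups on $\R^2\times S^{n-2}$, which the Euler characteristic then rules out.
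\end{remark}

The article is organized in four further sections.
Section~\ref{sec:models} describes the model spaces and their infinitesimal deformations.
In Section~\ref{sec:approx}, we carry out the surgery and invert the linearized operator.
The Ricci-flat metrics are obtained in Section~\ref{sec:exact}.
Section~\ref{sec:Killing} analyzes their Killing fields and completes the proofs of the results above.

\section{Properties of the model spaces}\label{sec:models}

Throughout, $n=2m+1\geq5$ and $q\coloneqq n-2\geq3$.
On functions, $\Delta=\tr\nabla^2$.
We write $\Delta_L$ for the Lichnerowicz Laplacian, $\beta h\coloneqq-\div h+\frac12\upd\tr h$ for the Bianchi operator, and $\delta^*\xi$ for the symmetrized covariant derivative of a $1$-form.
The linearization of the Ricci tensor and the Bochner formula read
\begin{align}\label{eq:lin}
\ric'(h)=\tfrac12\Delta_Lh-\delta^*\beta h,\qquad 2\beta\delta^*\xi=\nabla^*\nabla\xi-\ric(\xi^\sharp,\cdot\,),
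\end{align}
see \cite[Ch.~1]{Bes}.
On a Ricci-flat manifold, $\Delta_L=\nabla^*\nabla-2\mathring R$, and the Laplacians commute with trace, divergence and Hessian.
A tensor in the kernel of $\nabla^*\nabla$ has subharmonic squared norm, so it vanishes if it tends to zero at infinity.
In particular, if $\Lie_Zg$ is trace- and divergence-free (TT) for a Ricci-flat metric $g$, and $|Z|\to0$ at infinity, then $Z=0$.

\subsection{The Myers--Perry metrics}

Let $J$ be the Hopf field $z\mapsto iz$ on the unit sphere $S^q\subset\C^m$, and $\sigma\coloneqq\gsph(J,\cdot\,)$.
For $a\in\R$, let $r_a\geq1$ be the unique positive zero of $F(r)\coloneqq1-r^{1-q}-a^2r^{-1-q}$.
On $\{(\tau,r,z')\in\R\times(r_a,\infty)\times S^q\}$, the metric
\begin{align}\label{eq:MP}
g_a\coloneqq\upd\tau^2+F^{-1}\upd r^2+r^2\gsph-r^{1-q}(\upd\tau-a\sigma)^2
\end{align}
is Ricci-flat.
It is the Myers--Perry solution \cite{MP} with equal rotation parameters, in the form of \cite{KLR}, with time and rotation parameter made imaginary (cf.\ \cite{DGGH}).
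Completing the square gives
\begin{align*}
g_a=\frac{r^2F}{w^2}\upd\tau^2+\frac{\upd r^2}{F}+w^2(\sigma+\omega\,\upd\tau)^2+r^2(\gsph-\sigma^2),
\end{align*}
where $w^2\coloneqq r^2-a^2r^{1-q}=r^2F+r^{3-q}$ and $\omega\coloneqq ar^{1-q}w^{-2}$.
We set
\begin{align*}
\Omega\coloneqq\omega(r_a)=\frac{a}{r_a^2},\qquad L\coloneqq\frac{4\pi}{r_a^{(q-1)/2}F'(r_a)},\qquad \theta\coloneqq\frac{2\pi\tau}{L},\qquad z\coloneqq e^{i\Omega\tau}z'.
\end{align*}
In the coordinates $(\sqrt{r-r_a}\,e^{i\theta},z)$, the metric extends to a smooth complete metric on
\begin{align*}
N\coloneqq\R^2\times S^q,
\end{align*}
and it depends smoothly on $a$.
The coordinates $(\tau,rz')$ show that it is AF with twist $e^{-i\Omega L}$.
The Killing field
\begin{align}\label{eq:T}
T\coloneqq\partial_\tau=\frac{2\pi}{L}\partial_\theta+\Omega J
\end{align}
is bounded, and it equals $\Omega J$ on the bolt $\{r=r_a\}$.
For $a=0$, we recover the Schwarzschild metric
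\begin{align*}
g_0=f\,\upd\tau^2+f^{-1}\upd r^2+r^2\gsph,\qquad f=1-r^{1-q},\qquad L=\frac{4\pi}{q-1}.
\end{align*}

On the universal cover of the end, $r^{-2}g_a$ has bounded geometry on balls of radius comparable to $r$.
Estimates for derivatives at infinity are always obtained from Schauder estimates on these balls.

\begin{lemma}\label{lem:decay}
Let $b\in(0,q)$ with $b\neq q-1$.
There are $R,C>0$, depending only on $n$ and $b$, such that the following holds for $|a|\leq1$.
If $h$ is a symmetric $2$-tensor on $\{r\geq R\}\subset(N,g_a)$ with $|h|\to0$ at infinity, then
\begin{align*}
|h|\leq C\,r^{-\min\{b,q-1\}}\Bigl(\sup_{r=R}|h|+\sup_{r\geq R}r^{b+2}|\Delta_Lh|\Bigr).
\end{align*}
\end{lemma}
\begin{proof}
Since $|\Rm|=O(r^{-q-1})$, Kato's inequality gives $P|h|\leq|\Delta_Lh|$ wherever $h\neq0$, where $P\coloneqq-\Delta-C_0r^{-q-1}$ for a suitable $C_0$.
On functions of $r$ we have $\Delta\phi=r^{-q}(r^qF\phi')'$, so
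\begin{align*}
P(r^{-t})=t(q-1-t)r^{-t-2}+O(r^{-t-q-1}).
\end{align*}
Take $\phi\coloneqq r^{-b}$ if $b<q-1$, and $\phi\coloneqq r^{1-q}-r^{-b}$ otherwise.
For large $R$, we have $\phi>0$ and $P\phi\geq cr^{-b-2}$ on $\{r\geq R\}$, and also $P\psi>0$ for $\psi\coloneqq1+r^{-1/2}$.
Choose $C_1$ such that $C_1\phi\geq|h|$ on $\{r=R\}$ and $C_1P\phi\geq|\Delta_Lh|$.
Then $(C_1\phi-|h|)/\psi$ tends to zero at infinity and cannot have a negative interior minimum.
Hence $|h|\leq C_1\phi$.
\end{proof}

\subsection{Stationary deformations of the Schwarzschild metric}

The equation $(r^qf\eta')'=q\,r^{q-2}\eta$ has, up to a factor, a unique solution that is smooth at $r=1$.
We may take it positive, and then it is increasing.
Infinity is a regular singular point with exponents $1$ and $-q$, so we can normalize $\eta=r+O(r^{2-q})$, with the corresponding bounds on derivatives.
For $v\in\R^{q+1}$, the function $y_v\coloneqq\eta(r)\langle v,z\rangle$ is harmonic on $(N,g_0)$.
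Thus
\begin{align*}
\Xi_v\coloneqq\nabla^2y_v
\end{align*}
is a TT-tensor with $\Delta_L\Xi_v=0$ and $\nabla^l\Xi_v=O(r^{-q-l})$.
It is non-zero for $v\neq0$, because $g_0$ has no parallel vector field.
These tensors are the infinitesimal translations of the black hole.

\begin{proposition}\label{prop:kernel}
Let $h$ be a $\partial_\tau$-invariant symmetric $2$-tensor on $(N,g_0)$ with $\Delta_Lh=0$ and $|h|\to0$ at infinity.
Then $h=\Xi_v$ for some $v\in\R^{q+1}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:decay}, $\nabla^lh=O(r^{1-q-l})$.
The trace and the divergence of $h$ are harmonic and decay, so $h$ is TT and $\ric'(h)=0$.
We write $\tr_2h$ for the trace of $h$ over the directions tangent to $\R^2$.

\emph{Step 1: If $\tr_2h\equiv0$, then $h=0$.}
The curvature operator is diagonal in every orthonormal frame adapted to $\R^2\times S^q$.
The sectional curvatures of the planes tangent to $\R^2$, the mixed planes and the planes tangent to $S^q$ are $r^{-q-1}$ times
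\begin{align*}
\tfrac12q(q-1),\qquad-\tfrac12(q-1),\qquad1,
\end{align*}
respectively.
We have $\langle\mathring Rh,h\rangle=\sum_{i\neq l}K_{il}(h_{ii}h_{ll}-h_{il}^2)$, and both partial traces of $h$ vanish.
Hence $2\langle\mathring Rh,h\rangle\leq(q-1)r^{-q-1}|h|^2$, and $-\Delta|h|\leq(q-1)r^{-q-1}|h|$ wherever $h\neq0$.
On the other hand, $\phi\coloneqq r^{-3/2}$ satisfies
\begin{align*}
-\Delta\phi=\tfrac32\bigl((q-\tfrac52)r^{-2}+\tfrac32r^{-q-1}\bigr)\phi\geq\tfrac32(q-1)r^{-q-1}\phi.
\end{align*}
So $|h|/\phi$ has no positive maximum.
As it tends to zero at infinity, $h=0$.

\emph{Step 2: Separation of variables.}
By Step~1, the part of $h$ that is odd under $\tau\mapsto-\tau$ vanishes.
Let $h_l$ be the projection of $h$ onto the $\SO(q+1)$-isotypic component of the spherical harmonics of degree $l$.
It satisfies the hypotheses of the proposition, and $\tr_2h_l$ is the part of $\tr_2h$ of degree $l$.
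It suffices to show that $h_l=0$ for $l\neq1$ and $h_1=\Xi_v$, since Step~1 then applies to $h-h_1$.

Write $g_0=\upd t^2+u^2\upd\tau^2+r^2\gsph$, where $t$ is the distance from the bolt and $u=\sqrt f=\dot r$.
A dot denotes $\partial_t$, and a prime denotes $\partial_r$.
The functions $\mu_1\coloneqq\dot u/u$ and $\mu_2\coloneqq\dot r/r$ satisfy
\begin{align*}
\dot\mu_1=-\mu_1(\mu_1+q\mu_2),\qquad2\mu_1\mu_2+(q-1)\mu_2^2=(q-1)r^{-2}.
\end{align*}
By the standard decomposition of tensors on $S^q$, we may assume that
\begin{align*}
h=2S\,(\lambda_0\,\upd t^2+\nu_0\,u^2\upd\tau^2+\kappa_0\,r^2\gsph)+2b_1\,\upd t\cdot\upd S+2b_2\,r^2\nabla^2_{\mathrm{sph}}S
\end{align*}
for a single spherical harmonic $S$ with eigenvalue $\Lambda=l(l+q-1)$.
Here $b_2=0$ if $l\leq1$, and $b_1=0$ if $l=0$.
Smoothness means that $b_1$ is odd in $t$, the other coefficients are even, and $\lambda_0=\nu_0$ at $t=0$.
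For odd $\alpha_1$ and even $\alpha_2$, the vector field $Z=\alpha_1S\partial_t+\alpha_2\grad_{\mathrm{sph}}S$ is smooth, and $\Lie_Zg_0$ has the coefficients
\begin{align*}
(\lambda_0,\nu_0,\kappa_0,b_1,b_2)=(\dot\alpha_1,\ \mu_1\alpha_1,\ \mu_2\alpha_1,\ \alpha_1+r^2\dot\alpha_2,\ \alpha_2).
\end{align*}

In each case below, we reduce $h$ to a smooth solution of the linearized Einstein equation of the diagonal form
\begin{align}\label{eq:diag}
2S\,(\lambda\,\upd t^2+\nu\,u^2\upd\tau^2+\kappa\,r^2\gsph),
\end{align}
which for $l\geq2$ is the Regge--Wheeler gauge \cite{RW}.
Under such a variation, the principal curvatures $\mu_1,\mu_2$ of the level sets of $t$ change by $(\dot\nu-\mu_1\lambda)S$ and $(\dot\kappa-\mu_2\lambda)S$.
Their scalar curvature changes by $2r^{-2}\bigl(\Lambda\nu+(q-1)(\Lambda-q)\kappa\bigr)S$.
The trace-free spherical part of $\ric'$, the Codazzi and Gau\ss{} constraints, and the equation $\Delta\log|\partial_\tau|=0$ now give, in this order,
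\begin{align}
\nu+\lambda+(q-2)\kappa&=0&&(l\geq2),\label{eq:E1}\\
\dot\nu+(q-1)\dot\kappa&=(\mu_1+(q-1)\mu_2)\lambda+(\mu_2-\mu_1)\nu&&(l\geq1),\label{eq:E2}\\
\mu_2\dot\nu+(\mu_1+(q-1)\mu_2)\dot\kappa&=r^{-2}\Bigl(\tfrac{\Lambda}{q}\bigl(\nu+(q-1)\kappa\bigr)+(q-1)(\lambda-\kappa)\Bigr),\label{eq:E3}\\
\ddot\nu+(2\mu_1+q\mu_2)\dot\nu&=\mu_1(\dot\lambda-q\dot\kappa)+\Lambda r^{-2}\nu.\label{eq:E4}
\end{align}

\emph{Step 3: The case $l\geq2$.}
With $\alpha_2=b_2$ and $\alpha_1=b_1-r^2\dot b_2$, the tensor $h-\Lie_Zg_0$ has the form \eqref{eq:diag}.
Moreover, $|Z|=O(r^{2-q})$ and $\lambda,\nu,\kappa=O(r^{1-q})$.
Put $\psi\coloneqq\nu+(q-1)\kappa$, so that $\lambda=\kappa-\psi$ by \eqref{eq:E1}.
Then \eqref{eq:E2} and \eqref{eq:E3} become
\begin{align*}
\dot\psi+(2\mu_1+(q-2)\mu_2)\psi=q\mu_1\kappa,\qquad\mu_2\dot\psi+\mu_1\dot\kappa=r^{-2}\bigl(\tfrac\Lambda q-q+1\bigr)\psi.
\end{align*}
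In terms of $\Phi\coloneqq fr^{q-2}\psi$, the first equation says $2r^2\Phi'=q(q-1)\kappa$, and the second one turns into
\begin{align*}
r^2\Phi''+(q+2)r\Phi'=\Bigl(\frac\Lambda f-q\Bigr)\Phi.
\end{align*}
The coefficient on the right is positive, $\Phi(1)=0$, and $\Phi=O(r^{-1})$.
The maximum principle gives $\Phi=0$, and hence $\kappa=\nu=\lambda=0$.
Thus $h=\Lie_Zg_0$ with $|Z|\to0$, and so $h=0$.

\emph{Step 4: The case $l=1$.}
Here $\nabla^2_{\mathrm{sph}}S=-S\gsph$.
Take $\alpha_1=\nu_0/\mu_1$, which is smooth and odd since $\dot u>0$, and let $\alpha_2$ solve $r^2\dot\alpha_2=b_1-\alpha_1$.
Then $h-\Lie_Zg_0$ has the form \eqref{eq:diag} with $\nu=0$.
Equations \eqref{eq:E2} and \eqref{eq:E4} give $(q-1)\dot\kappa=(\mu_1+(q-1)\mu_2)\lambda$ and $\dot\lambda=q\dot\kappa$.
Therefore $\lambda=Cu^{q/(q-1)}r^q$.
Smoothness requires $\lambda=O(t^2)$, whereas $q/(q-1)<2$, so $C=0$.
Then $\kappa$ is constant, and it can be removed by adding a constant to $\alpha_2$.
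Thus $h=\Lie_Zg_0$.

As $h$ is TT, both $Z$ and $\upd Z^\flat$ are divergence-free.
We have $\upd Z^\flat=\gamma\,\upd t\wedge\upd S$ with $\gamma=\partial_t(r^2\alpha_2)-\alpha_1$, and the $\upd t$-component of its divergence is $\pm qr^{-2}\gamma S$.
Hence $\gamma=0$, and $Z$ is the gradient of the smooth harmonic function $r^2\alpha_2S$.
It follows that $h=\Xi_v$ for some $v$.

\emph{Step 5: The case $l=0$.}
Let $S=1$, $c\coloneqq\kappa_0|_{t=0}$ and $\alpha_1=(\kappa_0-c)/\mu_2$, which is smooth and odd.
Then $h-2cg_0-\Lie_Zg_0$ has the form \eqref{eq:diag} with $\kappa=0$.
By \eqref{eq:E4}, the function $\dot\nu/\mu_1+\nu-\lambda$ is constant, and it vanishes at $t=0$.
Together with \eqref{eq:E3}, this yields
\begin{align*}
rf\nu'=(q-1)\lambda,\qquad\nu=(1-2r^{q-1})\lambda.
\end{align*}
Every non-zero solution blows up like $(r-1)^{-1}$ at the bolt, so $\nu=\lambda=0$.
Now $\nu_0=c+\mu_1\alpha_1$ and $\mu_1\alpha_1$ both tend to zero at infinity, so $c=0$.
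Then $|Z|=O(r^{2-q})$, and again $h=0$.
\end{proof}

\subsection{A free circle action}

Let $H$ be the vector field on $N$ whose flow is $z\mapsto(e^{it}z_1,e^{-it}z_2,\dots,e^{-it}z_m)$.
The Killing field
\begin{align*}
Y\coloneqq\partial_\theta+H
\end{align*}
of $g_a$ generates a free circle action of period $2\pi$.

\begin{corollary}\label{cor:nondeg}
There is $a_0\in(0,1]$ such that the following holds for $0<a\leq a_0$.
We have $0<\Omega L<2\pi$, and every symmetric $2$-tensor on $(N,g_a)$ that is invariant under $\partial_\theta$ and $H$, lies in the kernel of $\Delta_L$ and tends to zero at infinity is zero.
\end{corollary}
\begin{proof}
The first assertion is clear.
Suppose that there are non-zero such tensors $h_i$ for a sequence $a_i\to0$.
Take $R$ from Lemma~\ref{lem:decay} with $b=\frac12$.
By that lemma, we may normalize $\sup_{r\leq R}|h_i|=1$, and then $|h_i|\leq Cr^{-1/2}$.
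A subsequence converges to a non-zero tensor on $(N,g_0)$ with the same properties.
By Proposition~\ref{prop:kernel}, it equals $\Xi_v$ for an $H$-invariant vector $v\neq0$.
There is no such vector.
\end{proof}

\begin{setup}\label{setup}
From now on, we fix $a\in(0,a_0]$ and $j\geq1$.
Let $G_0$ be the compact group of isometries of $g_a$ generated by the flows of $\partial_\theta$ and $H$, the group $\mathrm U(m-2)$ acting on $(z_3,\dots,z_m)$, and the involution $(\theta,z)\mapsto(-\theta,\bar z)$.
Let $G$ be generated by $G_0$ and $z_1\mapsto e^{2\pi i/j}z_1$.
This group preserves $Y$ up to sign, so it acts on the Riemannian quotient $B\coloneqq N/S^1$, of dimension $q+1$.
We regard $\ell\coloneqq|Y|$ as a function on $B$.
For $\vartheta\in I\coloneqq[\frac\pi8,\frac{3\pi}8]$, let $p_\vartheta\in B$ be the image of the point $z_\vartheta\coloneqq(\cos\vartheta,\sin\vartheta,0,\dots,0)$ of the bolt.
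Let $e\in T_{p_\vartheta}B$ be the unit vector in the direction of $\partial_\vartheta p_\vartheta$, and let $\cO_\vartheta\subset N$ be the preimage of $G\cdot p_\vartheta$.
\end{setup}

\begin{lemma}\label{lem:points}
In Setup~\ref{setup}, the following holds for all $\vartheta\in I$.
\begin{enumerate}[(i)]
\item The stabilizer of $p_\vartheta$ is $G_0$, and $\cO_\vartheta$ consists of $j$ circles.
\item The vectors in $T_{p_\vartheta}B$ fixed by $G_0$ are the multiples of $e$.
\item We have $\grad\log\ell=D(\vartheta)e$ at $p_\vartheta$, where $D$ is smooth and $D(\frac\pi8)>0>D(\frac{3\pi}8)$.
\item The field $T$ is not tangent to $\cO_\vartheta$ at $z_\vartheta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G_0$ fixes $p_\vartheta$, and the $H$-invariant function $z_1z_2$ distinguishes the $j$ images of $p_\vartheta$.
This gives (i).
The space $T_{p_\vartheta}B$ is the sum of $\R e$, the plane $\R^2$ normal to the bolt, $\C^{m-2}$, and the line of imaginary directions in $\C^2$ modulo $H$.
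On the last three summands, respectively, the rotations, $\mathrm U(m-2)$ and the involution fix no non-zero vector.
This gives (ii).
On the bolt, $Y=H$, and $\sigma(H)=\cos2\vartheta$ at $z_\vartheta$.
Hence
\begin{align*}
\ell(p_\vartheta)^2=r_a^2-a^2r_a^{1-q}\cos^22\vartheta,
\end{align*}
which together with (ii) implies (iii).
Finally, (iv) follows from \eqref{eq:T}, as $\Omega\neq0$ and $J$, $H$ are linearly independent at $z_\vartheta$.
\end{proof}

For $k\geq5$, let $N_k$ be the quotient of $N$ by the subgroup $\Z_k$ of the circle generated by $Y$.
In the coordinates $(\tau,rz')$ on the end, the generator of $\Z_k$ is a screw motion whose $k$-th power is the original identification.
So $(N_k,g_a)$ is AF with model $E_{L/k,A_k}$, where
\begin{align}\label{eq:twist}
A_k=\mathrm{diag}(e^{i\varphi_-},e^{-i\varphi_+},\dots,e^{-i\varphi_+}),\qquad\varphi_\pm=\frac{2\pi\pm\Omega L}{k},\qquad0<\varphi_-<\varphi_+<\pi.
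\end{align}
In particular, $A_k$ fixes no non-zero vector.

\section{Constructing approximate solutions}\label{sec:approx}

In this section and the following ones, $k$ is large.
Constants may depend on $n$, $a$ and $j$, but not on $k$ or $\vartheta\in I$ unless stated otherwise.

\subsection{Surgery along short orbits}

Choose normal coordinates $x\in\R^{q+1}$ on $B$ around $p_\vartheta$, depending smoothly on $\vartheta$, such that $e$ is the first basis vector and the action of $G_0$ on $\R^{q+1}$ does not depend on $\vartheta$.
Fix a small $r_0>0$ such that the ball $\{|x|<3r_0\}$ is embedded and its $j$ images under $G$ are disjoint.
We describe the construction in this ball and transport it to the other ones by $G$.

Trivialize the circle bundle $N_k\to B$ over the ball by horizontal lifts of radial geodesics.
Let $s$ be the fiber coordinate that measures arc length on the central fiber, so that it has period $2\pi\ell(p_\vartheta)/k$.
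The group $G_0$ acts by maps of the form $(s,x)\mapsto(\pm s+s_0,Ox)$ with $O$ orthogonal.
With $\gfl\coloneqq\upd s^2+|\upd x|^2$, we have
\begin{align}\label{eq:Taylor}
g_a=\gfl+\gamma,\qquad\gamma=\gamma_1+O(|x|^2),\qquad\gamma_1=2D(\vartheta)x^1\upd s^2+2\mathcal A\cdot\upd s,
\end{align}
where $\mathcal A$ is a $1$-form on $\R^{q+1}$ with linear coefficients.
The coefficients of $\gamma$ are smooth functions of $(x,\vartheta)$ and do not depend on $s$ or $k$.

Set
\begin{align*}
\epsilon\coloneqq\frac{(q-1)\ell(p_\vartheta)}{2k}.
\end{align*}
Then $s/\epsilon$ has period $4\pi/(q-1)$.
Hence
\begin{align}\label{eq:ident}
(\tau,rz)=\epsilon^{-1}(s,x)
\end{align}
identifies $\{\epsilon<|x|<3r_0\}$ with the region $\{1<r<3r_0/\epsilon\}$ of the Schwarzschild manifold $(N,g_0)$.
We remove $\{|x|\leq\epsilon\}$ from $N_k$ and attach $\{r<3r_0/\epsilon\}\subset N$ along \eqref{eq:ident}.
Doing so in all $j$ balls produces a $G$-manifold $M=M_{k,\vartheta}$.
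On the attached piece, $|x|=\epsilon r$ is a smooth function.
The zero set of $Y$ in $M$ consists of the $j$ new bolts $\{|x|=\epsilon\}$.

\begin{lemma}\label{lem:top}
The manifold $M$ is simply connected and $b_2(M)=j$.
\end{lemma}
\begin{proof}
The manifold $N_k$ is a plane bundle over a lens space.
So $H_2(N_k;\mathbb Q)=0$, and $\pi_1(N_k)=\Z_k$ is generated by an orbit of $Y$.
Removing $j$ circles, which have codimension $q+1\geq4$, changes neither group.
Each attached copy of $D^2\times S^q$ contributes one $n$-cell and one $2$-cell, the latter glued along an orbit of $Y$.
\end{proof}

Fix a smooth function $\chi\colon\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.
We define a $G$-invariant metric $\tilde g$ on $M$ by $\tilde g\coloneqq g_a$ outside the balls, and by
\begin{align*}
\tilde g\coloneqq\gfl+\Bigl(1-\chi\bigl(\tfrac{|x|}{r_0}\bigr)\Bigr)(\epsilon^2g_0-\gfl)+\chi\bigl(\tfrac{|x|}{2\epsilon}\bigr)\gamma
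\end{align*}
inside.
It equals $\epsilon^2g_0$ for $|x|\leq2\epsilon$, and $g_a$ for $|x|\geq2r_0$.

Let $\rho$ be a smooth $G$-invariant function on $M$ that equals $|x|$ on $\{|x|\leq2r_0\}$, equals $r$ far out in the end, and is uniformly comparable to $1$ in between.
Around every $P\in M$, there is a local diffeomorphism from the Euclidean unit ball under which $\rho(P)^{-2}\tilde g$ is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives.
Near the new bolts, we use charts of $(N,g_0)$.
In the necks and in the end, we use the coordinates above with the circle unwrapped, and in the remaining region we use charts of $(N,g_a)$.
Fix $\alpha\in(0,1)$, and let $[\,\cdot\,]_\alpha$ be the $\tilde g$-H\"older seminorm on these charts.
We denote by $\cX$ and $\cY$ the Banach spaces of $G$-invariant symmetric $2$-tensors on $M$ with the norms
\begin{align*}
\|h\|_\cX&\coloneqq\sup_M\rho^{1/2}\bigl(|h|+\rho|\nabla h|+\rho^2|\nabla^2h|+\rho^{2+\alpha}[\nabla^2h]_\alpha\bigr),\\
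\|\phi\|_\cY&\coloneqq\sup_M\rho^{5/2}\bigl(|\phi|+\rho^\alpha[\phi]_\alpha\bigr).
\end{align*}

\begin{lemma}\label{lem:error}
We have $\|\ric^{\tilde g}\|_\cY\leq C\epsilon^{3/2}$.
\end{lemma}
\begin{proof}
The Ricci tensor is supported in $\{2\epsilon\leq|x|\leq2r_0\}$.
There, $\epsilon^2g_0-\gfl=O((\epsilon/|x|)^{q-1})$ and $\gamma=O(|x|)$ in all scale-invariant norms.
On $\{4\epsilon\leq|x|\leq r_0\}$, we have $\tilde g=\gfl+(\epsilon^2g_0-\gfl)+\gamma$, and dropping either or both of the last two summands gives a Ricci-flat metric.
So only mixed terms contribute, and
\begin{align*}
|\ric^{\tilde g}|\leq C|x|^{-2}\cdot(\epsilon/|x|)^{q-1}\cdot|x|.
\end{align*}
The same bound holds in the two transition regions, by comparison with $\epsilon^2g_0$ and $g_a$, respectively.
Derivatives are estimated in the same way.
Since $q\geq3$, we get $|x|^{5/2}|\ric^{\tilde g}|\leq C\epsilon^2|x|^{-1/2}\leq C\epsilon^{3/2}$.
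\end{proof}

\subsection{Inverting the linearized operator}

By Proposition~\ref{prop:kernel} and Lemma~\ref{lem:points}, the symmetry leaves only the translation $\Xi_e$ as a possible obstruction.
Let $\zeta_0$ be the product of $\Xi_e$ with a non-negative, compactly supported function of $r$, chosen such that $\int_N\langle\zeta_0,\Xi_e\rangle>0$.
Here and below, integrals over $N$ are taken with respect to $g_0$.
Using \eqref{eq:ident}, we regard $\zeta\coloneqq\epsilon^{-1/2}\zeta_0$ as a $G$-invariant tensor on $M$, and then $\|\zeta\|_\cY\leq C$.
Conversely, we regard tensors on $\{|x|<3r_0\}$ as tensors on a large subset of $N$, and we set
\begin{align*}
\cX_0\coloneqq\Bigl\{h\in\cX\Bigm|\int_N\langle h,\zeta_0\rangle=0\Bigr\}.
\end{align*}
We will repeatedly use that
\begin{align}\label{eq:Green}
\lim_{R\to\infty}\int_{\{r\leq R\}}\langle\Delta_Lh,\Xi_e\rangle=0\qquad\text{if }|h|+r|\nabla h|=O(r^{-1/2})\text{ on }(N,g_0).
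\end{align}
Indeed, the boundary term in Green's formula is $O(R^q\cdot R^{-q}\cdot R^{-3/2})$.

\begin{proposition}\label{prop:linear}
For all large $k$ and all $\vartheta\in I$, the operator
\begin{align*}
\cX_0\times\R\longrightarrow\cY,\qquad(h,\lambda)\longmapsto\tfrac12\Delta_L^{\tilde g}h-\lambda\zeta
\end{align*}
is an isomorphism, and its inverse is bounded uniformly in $k$ and $\vartheta$.
\end{proposition}
\begin{proof}
We first show that the operator is uniformly bounded from below.
Otherwise, there are $k_i\to\infty$, $\vartheta_i\to\vartheta$ and $(h_i,\lambda_i)$ with $\|h_i\|_\cX+|\lambda_i|=1$ whose images tend to zero in $\cY$.
We pass to subsequences without further notice, and examine three regions.

\emph{The Schwarzschild region.}
Under \eqref{eq:ident}, $\epsilon^{-2}\tilde g\to g_0$ smoothly on compact sets.
The tensors $\epsilon^{-3/2}h_i$ converge in $C^2_{\mathrm{loc}}$ to a $G_0$-invariant, and in particular $\partial_\tau$-invariant, tensor $h$.
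It satisfies $|h|+r|\nabla h|\leq Cr^{-1/2}$ and $\frac12\Delta_Lh=\lambda\zeta_0$, where $\lambda=\lim\lambda_i$.
By \eqref{eq:Green}, $\lambda=0$.
Then Proposition~\ref{prop:kernel} and Lemma~\ref{lem:points}(ii) show that $h$ is a multiple of $\Xi_e$.
Since $\int_N\langle h,\zeta_0\rangle=0$, we get $h=0$.
So $\lambda_i\to0$, and $\rho^{1/2}|h_i|\to0$ uniformly on $\{\rho\leq c\epsilon\}$ for every $c$.

\emph{The Myers--Perry region.}
On compact subsets of $N\setminus\cO_\vartheta$, the lifts of $\tilde g$ converge to $g_a$.
The lifts of $h_i$ converge to a $G$-invariant tensor $h$ with $\Delta_Lh=0$ and $|h|\leq C\rho^{-1/2}$.
As $\cO_\vartheta$ has codimension at least four, $h$ is a distributional solution on all of $N$, and hence smooth.
It vanishes by Corollary~\ref{cor:nondeg}.
Lemma~\ref{lem:decay} with $b=\frac12$ now shows that $\rho^{1/2}|h_i|\to0$ uniformly on $\{\rho\geq c\}$ for every $c>0$.

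\emph{The necks.}
Suppose that $\rho^{1/2}|h_i|$ stays bounded away from zero at points where $\rho=\rho_i$, with $\rho_i\to0$ and $\rho_i/\epsilon\to\infty$.
Dividing $(s,x)$ by $\rho_i$ and unwrapping the circle, we obtain in the limit a non-zero $s$-independent tensor on $\R\times(\R^{q+1}\setminus\{0\})$.
Its Cartesian components are harmonic and bounded by $C|x|^{-1/2}$.
They extend across $x=0$ and vanish by Liouville's theorem, which is a contradiction.

Thus $\sup\rho^{1/2}|h_i|\to0$ and $\lambda_i\to0$.
The Schauder estimates give $\|h_i\|_\cX\to0$, contradicting the normalization.

It remains to see that the operator has index zero for fixed $k$ and $\vartheta$.
In this part, constants may depend on both.
There is a compactly supported $G$-invariant function $V\geq0$ with $(-\Delta+V)\rho^{-1/2}\geq c\rho^{-5/2}$ on $M$.
Solving Dirichlet problems on an exhaustion, with $\rho^{-1/2}$ as a barrier for the norm of the solution, we see that $\nabla^*\nabla+V\colon\cX\to\cY$ is onto.
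It is injective by the maximum principle.
The difference $\Delta_L-\nabla^*\nabla-V$ has order zero and coefficients of size $O(\rho^{-q-1})$, so it is compact as a map $\cX\to\cY$.
Hence $\Delta_L\colon\cX\to\cY$ has index zero.
Restricting to the hyperplane $\cX_0$ and adding the variable $\lambda$ preserves the index.
\end{proof}

\section{Constructing the Ricci-flat metrics}\label{sec:exact}

\subsection{Solving the equation up to one obstruction}

We use DeTurck's gauge term and consider
\begin{align*}
\mathcal E(h)\coloneqq\ric^{\tilde g+h}+\delta^*_{\tilde g+h}\beta_{\tilde g}h=\ric^{\tilde g}+\tfrac12\Delta_L^{\tilde g}h+Q(h).
\end{align*}
By \eqref{eq:lin}, the remainder $Q(h)$ consists of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients depending smoothly on $h$.
Since $\rho\geq\epsilon$, there are $c,C>0$ such that
\begin{align}\label{eq:Q}
\|Q(h)-Q(h')\|_\cY\leq C\epsilon^{-1/2}(\|h\|_\cX+\|h'\|_\cX)\|h-h'\|_\cX
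\end{align}
whenever $\|h\|_\cX,\|h'\|_\cX\leq c\epsilon^{1/2}$.

\begin{proposition}\label{prop:fixed}
For all large $k$ and all $\vartheta\in I$, there are $h\in\cX_0$ and $\lambda=\lambda(k,\vartheta)\in\R$ with
\begin{align}\label{eq:solution}
\mathcal E(h)=\lambda\zeta,\qquad\|h\|_\cX+|\lambda|\leq C\epsilon^{3/2}.
\end{align}
They can be chosen such that $\vartheta\mapsto\lambda(k,\vartheta)$ is continuous.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:linear}, the equation is a fixed point problem in $\cX_0\times\R$.
Lemma~\ref{lem:error} and \eqref{eq:Q} show that the corresponding map preserves a ball of radius $C\epsilon^{3/2}$ and has Lipschitz constant $O(\epsilon)$ on it.
This gives existence.
After decreasing $c$, estimate \eqref{eq:Q} also gives uniqueness among all solutions with $\|h\|_\cX\leq c\epsilon^{1/2}$.

For fixed $k$, the manifolds $M_{k,\vartheta}$ form a smooth family of $G$-manifolds that is constant outside a compact set.
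We may therefore identify them equivariantly, in such a way that $\tilde g$ and $\zeta$ depend smoothly on $\vartheta$.
If $\vartheta_i\to\vartheta$, then the solutions subconverge in $C^2_{\mathrm{loc}}$ to a solution for $\vartheta$ of norm $O(\epsilon^{3/2})$.
Continuity follows from uniqueness.
\end{proof}

\subsection{Removing the obstruction}

The number $\lambda$ measures the force on the small black hole.
To leading order, it is given by the gradient of the orbit length.

\begin{proposition}\label{prop:force}
There is $c_0>0$ such that $\epsilon^{-3/2}\lambda(k,\vartheta)\to-c_0D(\vartheta)$ as $k\to\infty$, for every $\vartheta\in I$.
\end{proposition}
\begin{proof}
We work on $N$ by means of \eqref{eq:ident}, and write $x=rz$ in this proof.
By \eqref{eq:Taylor}, we have on compact sets
\begin{align*}
\epsilon^{-2}\tilde g=g_0+\epsilon\hat\gamma+O(\epsilon^2),\qquad\hat\gamma\coloneqq\chi(r/2)\bigl(2D(\vartheta)x^1\upd\tau^2+2\mathcal A\cdot\upd\tau\bigr).
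\end{align*}
By \eqref{eq:solution}, every sequence $k\to\infty$ has a subsequence along which $\epsilon^{-3/2}\lambda\to\hat\lambda$ and $\epsilon^{-3}h\to\hat h$ in $C^2_{\mathrm{loc}}$, where $|\hat h|+r|\nabla\hat h|\leq Cr^{-1/2}$.
The tensor $\mathcal E(h)$ does not change if $\tilde g$ and $h$ are both multiplied by $\epsilon^{-2}$.
Dividing the equation in \eqref{eq:solution} by $\epsilon$ and passing to the limit, we therefore obtain
\begin{align*}
\ric'(\hat\gamma)+\tfrac12\Delta_L\hat h=\hat\lambda\zeta_0
\end{align*}
on $(N,g_0)$.
For large $r$, the coefficients of $\hat\gamma$ are linear, so $\ric'(\hat\gamma)=O(r^{-q})$.
With \eqref{eq:Green}, it follows that
\begin{align}\label{eq:pairing}
\hat\lambda\int_N\langle\zeta_0,\Xi_e\rangle=\int_N\langle\ric'(\hat\gamma),\Xi_e\rangle.
\end{align}

The term involving $\mathcal A$ is odd under $\tau\mapsto-\tau$ and does not contribute.
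For the other term, consider the vector field $Z\coloneqq x^1x-\frac12|x|^2e$ on $\R^{q+1}$, which satisfies $\Lie_Z|\upd x|^2=2x^1|\upd x|^2$.
We can write
\begin{align*}
2\chi(r/2)\,x^1\upd\tau^2=2y_eg_0-\Lie_{\chi(r/2)Z}\,g_0+\gamma_2,\qquad\nabla^l\gamma_2=O(r^{2-q-l}).
\end{align*}
The operator $\ric'$ annihilates the Lie derivative.
Since $y_e$ is harmonic, the formula for a conformal change gives $\ric'(2y_eg_0)=-q\,\Xi_e$.
Finally, $\int_N\langle\ric'(\gamma_2),\Xi_e\rangle=0$ by \eqref{eq:lin} and integration by parts, because $\Xi_e$ is divergence-free, $\Delta_L\Xi_e=0$, and the boundary terms are $O(R^{1-q})$.
So the right-hand side of \eqref{eq:pairing} equals $-qD(\vartheta)\int_N|\Xi_e|^2$.
This determines $\hat\lambda$ independently of the subsequence.
\end{proof}

\begin{theorem}\label{thm:gluing}
Assume Setup~\ref{setup}.
For every large $k$, there are $\vartheta_k\in I$ and a $G$-invariant Ricci-flat metric $g=\tilde g+h$ on $M_{k,\vartheta_k}$ with $\|h\|_\cX\leq C\epsilon^{3/2}$.
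It is AF with twist $A_k$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:force} and Lemma~\ref{lem:points}(iii), the continuous function $\lambda(k,\cdot\,)$ has opposite signs at the endpoints of $I$ when $k$ is large.
Let $\vartheta_k$ be a zero.
Then $\mathcal E(h)=0$.
As $|h|\leq C\epsilon$, the metric $g$ is complete and the equation is elliptic, so $g$ is smooth.

The $1$-form $\xi\coloneqq\beta_{\tilde g}h$ tends to zero at infinity and satisfies $\ric^g=-\delta_g^*\xi$.
We show that it vanishes by the maximum principle argument of \cite{FLW}.
The contracted Bianchi identity and \eqref{eq:lin} give $\nabla^*\nabla\xi=\ric^g(\xi^\sharp,\cdot\,)$, and thus
\begin{align*}
\Delta|\xi|^2-\xi^\sharp(|\xi|^2)=2|\nabla\xi|^2\geq0
\end{align*}
with respect to $g$.
By the strong maximum principle, $\xi=0$.
Hence $g$ is Ricci-flat.

On the end, $\tilde g=g_a$ and $\Delta_Lh=-2Q(h)$.
If $|h|=O(r^{-b})$ with $b>0$, then Schauder estimates give $\nabla^lh=O(r^{-b-l})$ for all $l$, and so $\Delta_Lh=O(r^{-2b-2})$.
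Starting from $b=\frac12$ and applying Lemma~\ref{lem:decay} finitely many times, we reach $b=q-1=n-3$.
\end{proof}

\section{Killing fields of the glued metrics}\label{sec:Killing}

In this section, $(M,g)$ is the manifold from Theorem~\ref{thm:gluing}.
On the universal cover of the end, we use the Cartesian coordinates of the flat model.

\begin{lemma}\label{lem:Killing}
Let $K$ be a bounded Killing field on $(M,g)$.
Then there is $c\in\R$ with $\sup|K|=|c|$ and $|K-c\,\partial_\tau|\leq C|c|\,r^{-1/2}$ on the end, where $C$ does not depend on $k$.
Moreover, $[Y,K]=0$.
\end{lemma}
\begin{proof}
We may assume $\sup|K|=1$.
Uniformly in $k$, the curvature of $g$ is $O(r^{-5/2})$ and its Christoffel symbols are $O(r^{-3/2})$.
The Killing identity $\nabla^2K=\Rm*K$ gives $|\nabla^2K|\leq Cr^{-5/2}$.
By interpolation on balls of radius comparable to $r$ in the cover, $|\nabla K|\to0$.
Integrating along radial rays from infinity yields $|\nabla K|\leq Cr^{-3/2}$.
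So the Cartesian components of $K$ have derivatives bounded by $Cr^{-3/2}$, and they converge at the rate $r^{-1/2}$ to a constant vector.
This vector is invariant under $1\oplus A_k$, so it equals $c\,\partial_\tau$ by \eqref{eq:twist}.
Since $|K|^2$ is subharmonic, $\sup|K|=|c|$.

In particular, a bounded Killing field is determined by $c$.
The flow of $Y$ preserves $g$ and $\partial_\tau$, so it preserves $K$.
\end{proof}

\begin{proposition}\label{prop:noKilling}
For all large $k$, every bounded Killing field on $(M,g)$ vanishes.
\end{proposition}
\begin{proof}
Suppose that there are bounded Killing fields $K_k$ with $c=1$ for infinitely many $k$.
After passing to a subsequence, $\vartheta_k\to\vartheta$.
On compact subsets of $N\setminus\cO_\vartheta$, the lifts of $g$ converge to $g_a$ in $C^2$.
By the Killing identity, the lifts of $K_k$ subconverge in $C^1_{\mathrm{loc}}$ to a bounded Killing field $K$ of $g_a$ on $N\setminus\cO_\vartheta$.
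It satisfies $\nabla^*\nabla K=0$, so it extends smoothly across $\cO_\vartheta$.
By Lemma~\ref{lem:Killing}, $K-T$ tends to zero at infinity.
Hence $K=T$.

Let $\mathcal Z_k\subset M$ be the zero set of $Y$, that is, the union of the new bolts.
Since $K_k$ commutes with $Y$, its flow preserves $\mathcal Z_k$ and therefore the function $\dist^g(\,\cdot\,,\mathcal Z_k)$.
The regions $\{|x|\leq\sqrt\epsilon\}$ lie within distance $O(\sqrt\epsilon)$ of $\mathcal Z_k$, and outside of them $g=(1+o(1))g_a$.
So the lifts of $\dist^g(\,\cdot\,,\mathcal Z_k)$ converge to $\dist^{g_a}(\,\cdot\,,\cO_\vartheta)$, locally uniformly on $N\setminus\cO_\vartheta$.
It follows that the flow of $T$ preserves the distance to $\cO_\vartheta$, and thus $\cO_\vartheta$ itself.
This contradicts Lemma~\ref{lem:points}(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $(M,g)$ from Theorem~\ref{thm:gluing} with $k$ large.
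Its topology is described by Lemma~\ref{lem:top}, and it has no non-zero bounded Killing field by Proposition~\ref{prop:noKilling}.
By \eqref{eq:twist}, the twist has finite order if and only if $\Omega L\in2\pi\mathbb Q$.
The number $\Omega L$ depends continuously on $a$ and vanishes only for $a=0$, so both cases occur for suitable $a\in(0,a_0]$.

It remains to determine the holonomy.
The manifold is not flat, since it is simply connected and $b_2(M)>0$.
Suppose that $M=M_1\times M_2$ is a non-trivial Riemannian product, with $M_1$ not flat.
As the curvature tends to zero at infinity, $M_2$ is compact.
Then $M_1$ is non-compact, and so $M_2$ is flat.
This is impossible for a compact simply connected manifold of positive dimension.
By de Rham's theorem, the holonomy is irreducible.
Ricci-flat symmetric spaces are flat, so Berger's classification \cite[Ch.~10]{Bes} leaves only $\SO(n)$, and $G_2$ if $n=7$.
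In the latter case, the flow of $Y$ would preserve the parallel $3$-form and act through $G_2$ on the tangent space at a point of a new bolt.
There it fixes a $5$-dimensional subspace pointwise, which no non-trivial element of $G_2$ does.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
Let $K$ generate an effective isometric circle action of period $2\pi$.
The free orbits are dense and have length $2\pi|K|$.
If these lengths are bounded, then so is $K$, contradicting Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:five}]
The fields $\partial_\theta$ and $Y$ are linearly independent Killing fields of $g$.
Let $K$ be any Killing field.
For $n=5$, we have $|\Rm|=O(r^{-4})$.
Integrating the Killing identity along radial rays gives $|K|=O(r)$ and $|\nabla K|=O(1)$.
Consequently, the second derivatives of the Cartesian components of $K$ are $O(r^{-3})$.
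On the fundamental domain $\{0\leq\tau\leq L/k\}$, the first derivatives therefore converge at the rate $r^{-2}$ to a constant matrix.
This matrix is skew-symmetric and commutes with $1\oplus A_k$.
If it vanishes, then $K$ is bounded, and hence zero.
So the space of Killing fields embeds into the centralizer of $1\oplus A_k$ in $\mathfrak{so}(5)$, which is two-dimensional by \eqref{eq:twist}.
\end{proof}

\end{document}
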